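# Hint matrices and near-linear vertex Folkman numbers

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that for every fixed $r$ there is a $K_{k+1}$-free graph on $k^{1+o(1)}$ vertices in which every $r$-colouring of the vertices has a monochromatic $K_k$. This determines the exponent of the vertex Folkman numbers, for which the previous upper bound was $O(k^2\log^2k)$. The same graphs determine the exponent in a problem of Erdős, Gallai and Tuza on clique transversals. The proof uses a device resembling the matrix hints introduced for Levine's hat puzzle. A second, shorter construction disproves the conjecture of Alon, Friedgut, Kalai and Kindler on independent sets in random induced subgraphs.

## 1. Introduction

### Vertex Folkman numbers

Let $F(r,k)$ be the least order of a $K_{k+1}$-free graph in which every $r$-colouring of the vertices has a monochromatic $K_k$. Folkman [10] proved that it is finite. For fixed $r\ge2$, Dudek and Rödl [7] proved $F(r,k)=O(k^2\log^4k)$. Hàn, Rödl and Szabó [13] improved this to $O(k^2\log^2k)$, which to our knowledge is the best previous bound. The known lower bounds are linear in $k$, so the exponent was only known to lie between 1 and 2. We show that it is 1.

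**Theorem 1.** For every large $k$ and every $\delta\in(0,1]$ there is a graph with at most $\delta^{-9}k^{1+o(1)}$ vertices such that:

- (a) it contains no $K_{k+1}$;
- (b) every set containing at least a $\delta$ fraction of the vertices contains a $K_k$;
- (c) every maximal clique has at least $k^{1-o(1)}$ vertices.

The $o(1)$ terms tend to zero as $k\to\infty$, uniformly in $\delta$.

Taking $\delta=1/r$ and considering a largest colour class gives the following.

**Corollary 2.** We have $F(r,k)\le r^9k^{1+o(1)}$. In particular, $F(r,k)=k^{1+o(1)}$ for every fixed $r$.

### Clique transversals

Let $\tau(G)$ be the least size of a vertex set meeting every maximal clique of $G$. For $c\in(0,1)$, let $k_c(n)$ be the least $k$ such that $\tau(G)<(1-c)n$ for every $n$-vertex graph whose maximal cliques all have at least $k$ vertices. The problem of estimating $k_c(n)$ goes back to Erdős, Gallai and Tuza [9], who proved $k_c(n)\ge n^{\Omega(1/\log\log n)}$.

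**Corollary 3.** For every fixed $c\in(0,1)$, we have $k_c(n)=n^{1-o(1)}$.

*Proof.* The upper bound $k_c(n)\le n$ is trivial for large $n$. Apply Theorem 1 with $\delta=c/2$, choosing $k=n^{1-o(1)}$ so that the graph has $n_0\le n$ vertices. Replace each vertex by $\lfloor n/n_0\rfloor$ or $\lceil n/n_0\rceil$ pairwise nonadjacent copies, to get exactly $n$ vertices. The sizes of maximal cliques do not change. Any set of at least $cn$ vertices includes copies of at least $cn_0/2$ original vertices. It therefore contains a $K_k$, which is a maximal clique. Hence $\tau>(1-c)n$. ∎

Cooper and Hollars [6] ask, in complementary form, how large $\tau(G)/n$ times the size of a smallest maximal clique can be. They obtain $\Omega(n^{1/3}/\log n)$. The graphs above show that the answer is $n^{1-o(1)}$.

### Random induced subgraphs

Let $W_p$ contain each vertex of $G$ independently with probability $p$. As an approach to Levine's hat problem, Friedgut, Kalai and Kindler [12] made the following conjecture, restated with Alon as [2, Conjecture 2.9]. For each $\alpha\in(0,1/2)$ there is $\epsilon>0$ such that every $n$-vertex graph with $\alpha(G)\ge\alpha n$ satisfies
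$$\mathbb E\,\alpha(G[W_{1/2}])\le\alpha(G)-\epsilon n .$$
It was proved for $\alpha>1/4$, and for regular graphs when $\alpha>1/8$ [1, 2]. In the other direction it was known that $\epsilon\le\alpha2^{-\Omega(1/\alpha)}$ is necessary [2]. We show that the conjecture is false.

**Theorem 4.** For all $p,\eta\in(0,1)$ there are arbitrarily large graphs $G$ with $\alpha(G)\ge p|V(G)|/150$ and
$$\Pr\big[\alpha(G[W_p])=\alpha(G)\big]\ge1-\eta .$$
With 300 in place of 150, the graphs can be taken to be regular.

This also refutes the stronger Conjecture 2.8 of [2].

### The method

Buhler, Freiling, Graham, Kariv, Roche, Tiefenbruck, Van Alten and Yeroshkin [5] bound the value of Levine's hat game by giving the players a *matrix hint*. A stack of hats is generated by choosing a row of a fixed matrix at every level. The rows are revealed and only the column stays hidden. The optimum is then bounded separately for each hint.

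We use a similar device to bound an independence number. Our vertices are stacks, and an independent set is split according to the hints of its members. The matrix is designed so that two entries in the same row determine a hidden parameter. This lets us place many copies of a smaller graph on one vertex set without interference, while the hint-by-hint bound keeps the independence number exact.

The matrix comes from the sphere construction of Behrend [4], in the spirit of the induced matchings of Ruzsa and Szemerédi [14] and of Alon, Moitra and Sudakov [3]. The last step places graphs on the lines of a triangle-free geometry, as in [8, 11]. The proof of Theorem 4 has two further parallels with [5]: a finite configuration in which some part must fail, and the passing of rare failures to a higher tier.

We use three standard results:

- The isodiametric inequality: a compact set of diameter $D$ in $\mathbb R^d$ has volume at most that of a ball of diameter $D$.
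- Bertrand's postulate.
- The Chernoff bound $\Pr[X<\mathbb EX/2]\le e^{-\mathbb EX/8}$ for binomial $X$.

## 2. Three lemmas

From now on we work with independent sets and take complements at the end. Write $\mu(H)$ for the least size of a *maximal* independent set of $H$. Write $h(H)$ for the least size of a set meeting every *maximum* independent set.

### Models

Let $H$ be a graph, and take a set divided into parts, each of size $B\le\alpha(H)$. Label some of its elements by vertices of $H$. We require that every label is used, and that within each part the labels are distinct and form an independent set of $H$.

Define a graph on this set as follows. Each part is independent. Two elements in different parts are adjacent unless they carry distinct, nonadjacent labels. We call this graph a *model* of $H$.

**Lemma 5.** A model of $H$ has independence number $\alpha(H)$, and its maximal independent sets have size at least $\min(B,\mu(H))$. If fewer than $h(H)$ labels are absent from a subset $U$, then $U$ contains an independent set of size $\alpha(H)$.

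*Proof.* An independent set inside one part has size at most $B$, with equality if it is maximal. An independent set meeting two parts consists of labelled elements, whose labels are distinct and form an independent set of $H$. If the set is maximal, then so is its set of labels, because every label is used.

For the last assertion, take a maximum independent set of $H$ that avoids the absent labels, and choose one element of $U$ for each of its vertices. ∎

### The hint matrix

**Lemma 6.** Let $1/\varepsilon\ge10$ be an integer and put $m=4^{1/\varepsilon}$. There are positive integers $d,b,Q$, finite sets $A,X,Y\subset\mathbb R^d$, and a partition of $A$ into $Q$ *cells* of $b$ points each, with the following properties.

- **(M1)** $A$ has diameter at most 2, and $jy+A\subseteq X$ for all $j\in[m]$ and $y\in Y$.
- **(M2)** Every subset of $X$ of diameter at most 2 has at most $(1+\varepsilon)Qb$ points. Moreover, $X$ can be partitioned into at most $Q^\varepsilon$ such subsets.
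- **(M3)** Let $j\ne j'$ be in $[m]$, let $y,y'\in Y$, and let $C$ be a cell. If $x\in(jy+C)\cap(jy'+A)$ and $x'\in(j'y+C)\cap(j'y'+A)$, then $y=y'$.
- **(M4)** $Q^{1-\varepsilon}\le|Y|\le Q$, $\;b\le Q^7$, and $Q^\varepsilon\ge2$.

For each $y$, the sets $jy+C$ are the entries of a matrix with rows $C$ and columns $j$. Property (M3) says that points from two entries of one row determine $y$.

*Proof.* We take $d$ large, and asymptotics in this proof refer to $d\to\infty$. Put $\theta=d^{-1/3}$ and $\Lambda=d^{-2}\mathbb Z^d$. Let $\nu$ be $d^{2d}$ times the volume of the unit ball, so that $d^{3d/2}\le\nu\le d^{2d}$.

The cubes of side $d^{-2}$ centred at points of $\Lambda$ have diameter $\rho=d^{-3/2}$, and $(1\pm\rho)^d\to1$. Applying the isodiametric inequality to a union of these cubes shows that a subset of $\Lambda$ of diameter at most 2 has at most $(1+o(1))\nu$ points.

Let
$$A_0=\{a\in\Lambda:1-\theta^2\le|a|^2\le1\}.$$
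Its cubes cover the shell $\sqrt{1-\theta^2}+\rho\le|x|\le1-\rho$. Since $d\theta^2\to\infty$, we get $|A_0|=(1+o(1))\nu$.

A ball of radius $R$ can be covered by at most $(1+2R/r)^d$ balls of radius $r$. So $A_0$ splits into at most $(5/\theta)^d$ sets of diameter at most $\theta$. Cut each of these into cells of exactly $b=\lfloor\nu(\theta/5)^d/d\rfloor$ points, discarding fewer than $b$ points from each set. Let $A$ be the union of the cells. At most $\nu/d$ points are discarded, so
$$Qb=(1+o(1))\nu,\qquad Q=(1+o(1))\,d\,(5/\theta)^d=d^{(1/3+o(1))d}.$$

Let $X=\{x\in\Lambda:|x|\le m+1\}$. It is covered by $(2m+3)^d$ unit balls. Let $Y$ be a maximal set of lattice points in the unit ball with pairwise distances at least $3\theta$. Comparing volumes gives $(4\theta)^{-d}\le|Y|\le\theta^{-d}$. Properties (M1), (M2) and (M4) follow for large $d$.

For (M3), write $x=jy+a$ and $x'=j'y+a'$ with $a,a'\in C$, and put $z=y-y'$. The four points $a$, $a+jz$, $a'$, $a'+j'z$ lie in $A_0$. Comparing their squared norms gives
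$$\big|2\langle a,z\rangle+j|z|^2\big|\le\theta^2,\qquad\big|2\langle a',z\rangle+j'|z|^2\big|\le\theta^2 .$$
Subtracting and using $|a-a'|\le\theta$ gives $|z|^2\le2\theta|z|+2\theta^2$. Hence $|z|<3\theta$, and so $y=y'$. ∎

### A triangle-free geometry

For a prime $q$, a *line* will mean an affine line in $\mathbb F_q^3$ with direction $(1,u,u^2)$ for some $u\in\mathbb F_q$. There are $q^3$ lines. Each point lies on $q$ of them, and each line has exactly one point with any given first coordinate. Two points are *collinear* if they lie on such a line.

**Lemma 7.** Any set of pairwise collinear points lies on one line.

*Proof.* Otherwise three of the points form a triangle, whose sides have three distinct, linearly dependent directions. But three distinct vectors $(1,u,u^2)$ are independent, by the Vandermonde determinant. ∎

## 3. The main construction

Call $\beta\in[0,1]$ *attainable* if there are graphs $H_k$, one for every $k$, with
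$$\alpha(H_k)=k,\qquad\chi(H_k)\le k^{o(1)},\qquad\mu(H_k)\ge k^{1-o(1)},\qquad h(H_k)\ge k^{\beta-o(1)}.$$
Edgeless graphs show that 0 is attainable.

**Proposition 8.** If $\beta<1$ is attainable, then so is $\beta'=\beta+(1-\beta)^2/8$.

The iterates of this map tend to 1. Letting the number of iterations grow slowly enough with $k$ gives the following.

**Corollary 9.** The exponent 1 is attainable.

The rest of this section proves Proposition 8. Let the graphs $H_k$ witness that $\beta$ is attainable. Fix $\varepsilon$ and the objects given by Lemma 6. For all large $k$ we construct a graph $G$ with
$$\alpha(G)=k,\quad\chi(G)\le k^{3\varepsilon+o(1)},\quad\mu(G)\ge k^{1-5\varepsilon-o(1)},\quad h(G)\ge k^{\beta'-8\varepsilon-o(1)}.\tag{1}$$
Letting $\varepsilon\to0$ slowly enough with $k$ then proves the proposition.

### 3.1 Parameters

Put $\kappa=(1-\beta)/8$, so that $\beta'=\kappa+(1-\kappa)\beta\le1-\kappa$. Let $\ell$ be the largest multiple of $1/\varepsilon$ with $Q^\ell\le k^\kappa$. Then $Q^\ell=k^{\kappa-o(1)}$ and $\ell=\Theta(\log k)$. Put
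$$w=(1-\varepsilon)\ell,\qquad K=\binom{\ell}{\varepsilon\ell}Q^w,\qquad a=\lfloor k/K\rfloor .$$
By (M4), we have $K\le Q^\ell$ and $b^w\le k^{7\kappa}\le k/K$. So we may put $s=\lfloor a/b^w\rfloor\ge1$ and $B=sb^w$. Then
$$(a+1)/2\le B\le a .$$
It follows that each of $H_a$ and $H_{a+1}$ can be partitioned into $c=k^{o(1)}$ independent sets of size at most $B$, some possibly empty.

We choose two codes greedily.

- A set $T\subseteq[m]^\ell$ of $2c$ *types*, any two of which agree in at most $\varepsilon\ell$ positions. This is possible because the greedy procedure yields at least $m^{\varepsilon\ell}2^{-\ell}=2^\ell\ge2c$ words.
- A set of $N$ *codewords* in $Y^\ell$, any two of which differ in more than $6\varepsilon\ell$ positions. The greedy procedure gives
$$N\ge|Y|^{(1-6\varepsilon)\ell}2^{-\ell}\ge Q^{(1-8\varepsilon)\ell}.$$

We refer to the positions $i\in[\ell]$ as *levels*.

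### 3.2 Stacks and hints

A *stack* is a tuple $(t,P,x,\sigma)$, where:

- $t\in T$ and $\sigma\in[s]$;
- $P\subseteq[\ell]$ has size $\varepsilon\ell$;
- $x_i\in Y$ for $i\in P$, and $x_i\in X$ for $i\notin P$.

The stack *announces* the value $x_i$ at each level $i\in P$. It *fits* a value $z\in Y$ at level $i$ if either $i\in P$ and $x_i=z$, or $i\notin P$ and $x_i\in t_iz+A$.

For $y\in Y^\ell$, let $S_y$ be the set of stacks that fit $y_i$ at every level $i$. The *$y$-hint* of a stack in $S_y$ is $(P,(C_i)_{i\notin P})$, where $C_i$ is the cell containing $x_i-t_iy_i$. The stacks of $S_y$ with a given $y$-hint form a *$y$-group*. There are $K$ such groups, and each contains exactly $B$ stacks of each type.

Consider two stacks $(t,P,x,\sigma)$ and $(t',P,x',\sigma')$ with the same set $P$. They are *aligned* at a level $i\notin P$ if $t_i\ne t'_i$ and there are $z\in Y$ and a cell $C$ with
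$$x_i\in t_iz+C,\qquad x'_i\in t'_iz+C.$$
By (M3), $z$ is then the only value that both fit at level $i$. The two stacks are *linked* if $t\neq t'$ and they are aligned at all but at most $3\varepsilon\ell$ of the levels outside $P$. Stacks with different sets $P$ are never linked.

The definitions give two facts.

- **(L1)** Two stacks of different types in the same $y$-group are linked.
- **(L2)** If a linked pair lies in both $S_y$ and $S_{y'}$, then $y$ and $y'$ agree on $P$ and differ in at most $3\varepsilon\ell$ levels. In particular, a linked pair lies in $S_y$ for at most one codeword $y$.

### 3.3 The graph

For each codeword $y$, assign to each $y$-group $\Gamma$ a graph $H_\Gamma\in\{H_a,H_{a+1}\}$ in such a way that $\sum_\Gamma\alpha(H_\Gamma)=k$.

We make $\Gamma$ a model of $H_\Gamma$, with the $2c$ types as its parts. Split $T$ into $c$ pairs. For the $j$th pair, choose a uniformly random perfect matching between the two corresponding parts of $\Gamma$. Assign the vertices of the $j$th independent set of $H_\Gamma$ to distinct pairs of this matching, and label both members of a pair by the vertex assigned to it. The matchings are chosen independently over all $y$, $\Gamma$ and $j$.

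Let $G_y$ be the disjoint union of these $K$ models. It is a graph on $S_y$ with $\alpha(G_y)=k$.

The vertices of $G$ are all the stacks, together with disjoint sets $Z_1,\dots,Z_\ell$ of $\lfloor\varepsilon^2aK/\ell\rfloor$ new vertices each. The edges are as follows.

- **(E1)** Two stacks are adjacent if, at some level, one announces a value that the other does not fit.
- **(E2)** Two stacks of the same type are adjacent if $|x_i-x'_i|>2$ at some level $i$ where neither announces.
- **(E3)** Two linked stacks are adjacent, unless they lie in $S_y$ for a codeword $y$ and are nonadjacent in $G_y$.
- **(E4)** Every vertex of $Z_i$ is adjacent to every stack that announces at level $i$.

For every $y\in Y^\ell$, only (E3) produces edges inside $S_y$. Therefore (L1) and (L2) give
$$G[S_y]=G_y\quad\text{for every codeword }y.\tag{2}$$
In particular, $\alpha(G)\ge k$.

To bound $\chi(G)$, fix a partition of $X$ as in (M2). Colour a stack by its type, its set $P$, its announced values, and the parts of $X$ containing its other entries. Give all the sets $Z_i$ one further colour. This colouring is proper, so
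$$\chi(G)\le1+2c\cdot2^\ell Q^{\varepsilon\ell}Q^{\varepsilon\ell}\le k^{3\varepsilon+o(1)}.$$

The next two subsections hold for every choice of the matchings.

### 3.4 The independence number

Let $I$ be an independent set, and let $J$ be the set of stacks in $I$. Let $E$ be the set of levels at which no member of $J$ announces, and put $f=|E|$. By (E1), at each level $i\notin E$ exactly one value $y_i$ is announced, and every member of $J$ fits it. By (E4),
$$|I\setminus J|\le\varepsilon^2aK,\qquad\text{and }I=J\text{ if }f=0.\tag{3}$$

If some codeword disagrees with $(y_i)_{i\notin E}$ in at most $\varepsilon\ell$ levels, fix one such codeword $y^*$ and let $D\subseteq[\ell]\setminus E$ be the set of disagreements. Otherwise put $D=\varnothing$.

The *partial hint* of a stack in $J$ consists of its set $P$ and the cells containing $x_i-t_iy_i$ for $i\notin P\cup E\cup D$. Note that $P\cap E=\varnothing$. Give a partial hint $g$ with set $P$ the weight
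$$\omega(g)=Q^{|(E\cup D)\setminus P|}.$$
Summing over all possible partial hints gives
$$\sum_g\omega(g)=\binom{\ell-f}{\varepsilon\ell}Q^w\le(1-\varepsilon)^fK.\tag{4}$$

Let $J_g$ be the set of members of $J$ with partial hint $g$. We count those of a fixed type. The number of possibilities for $x_i$ is:

- one, if $i\in P$;
- at most $Qb$, if $i\in D\setminus P$;
- at most $(1+\varepsilon)Qb$, if $i\in E$, by (E2) and (M2);
- at most $b$ at every other level.

Including the $s$ choices of $\sigma$, we obtain
$$J_g\text{ has at most }B(1+\varepsilon)^f\omega(g)\text{ stacks of each type.}\tag{5}$$

**Case 1: $f>\varepsilon\ell$.** By (4) and (5),
$$|J|\le2c\,(1-\varepsilon^2)^{\varepsilon\ell}BK=o(k),$$
since $c=k^{o(1)}$, $\ell=\Theta(\log k)$ and $BK\le k$. With (3), this gives $|I|<k$.

**Case 2: $f\le\varepsilon\ell$.** Call $g$ *mixed* if $J_g$ contains at least two types.

*Claim.* If $g$ is mixed, then $y^*$ exists, and $J_g$ is contained in the union of at most $\omega(g)$ of the $y^*$-groups.

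Take any $u\in J_g$, and choose $v\in J_g$ of another type. At every level outside $P\cup E\cup D$ where their types differ, $u$ and $v$ are aligned with value $y_i$. This excludes at most $f+|D|+\varepsilon\ell\le3\varepsilon\ell$ levels outside $P$, so they are linked. Since they are nonadjacent, (E3) shows that both lie in $S_{y'}$ for some codeword $y'$.

We have $y'_i=y_i$ on $P$ and at the aligned levels just described. So outside $E\cup D$, the word $y'$ disagrees with $(y_i)$ in at most $\varepsilon\ell$ levels. It follows that $y^*$ exists, since otherwise $D=\varnothing$ and $y'$ would itself qualify. Also, $y'$ and $y^*$ differ in at most $3\varepsilon\ell$ levels, so $y'=y^*$.

Hence $J_g\subseteq S_{y^*}$. Since $y^*_i=y_i$ outside $E\cup D$, the $y^*$-hint of a member of $J_g$ is determined by $g$ and by its cells at the levels in $(E\cup D)\setminus P$. This proves the claim.

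Let $r$ be the number of $y^*$-groups met by the sets $J_g$ with $g$ mixed, where $r=0$ if no $g$ is mixed. By the claim, $r\le\sum_{g\text{ mixed}}\omega(g)$. Each of the other $K-r$ groups has independence number at least $a$, so (2) gives
$$\sum_{g\text{ mixed}}|J_g|\le k-(K-r)a .$$
(If no $g$ is mixed, this just says $0\le k-Ka$.) For the remaining partial hints, (4), (5) and $B\le a$ give
$$\sum_{g\text{ not mixed}}|J_g|\le a\big((1-\varepsilon^2)^fK-r\big).$$
Adding the two bounds,
$$|J|\le k-aK\big(1-(1-\varepsilon^2)^f\big).$$
The right side equals $k$ if $f=0$, and is at most $k-\varepsilon^2aK$ if $f\ge1$. By (3), $|I|\le k$ in either case.

Therefore $\alpha(G)=k$.

### 3.5 Maximal independent sets are large

Let $I$ be a maximal independent set, and define $E$ as above. If some $i$ lies in $E$, then $Z_i\subseteq I$, so $|I|\ge k^{1-o(1)}$. Otherwise $I\subseteq S_y$ for some $y\in Y^\ell$, and $I$ is maximal in $G[S_y]$.

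If $y$ is a codeword, then (2) and Lemma 5 give
$$|I|\ge K\min\big(B,\mu(H_a),\mu(H_{a+1})\big)\ge k^{1-o(1)}.$$

Suppose $y$ is not a codeword. At most one codeword differs from $y$ in at most $3\varepsilon\ell$ levels. Choose a set $P$ of $\varepsilon\ell$ levels containing a level at which that codeword differs from $y$. If there is no such codeword, choose any $P$. Let $S$ be the set of stacks in $S_y$ with this $P$.

The set $S$ is a union of components of $G[S_y]$, so $I\cap S$ is maximal in $G[S]$. By (L2), no linked pair in $S$ lies in $S_{y'}$ for a codeword $y'$. So two stacks of $S$ are adjacent exactly when they are linked. By (M3), they are aligned at level $i$ exactly when their types differ at $i$ and their $y$-hints have the same cell at $i$.

Consequently, the $B$ stacks of $S$ with a given type and hint are pairwise nonadjacent and have the same neighbours in $S$. Thus $I$ contains all or none of them. By maximality, each of the $Q^w$ hints with set $P$ differs in at most $3\varepsilon\ell$ cells from the hint of some member of $I\cap S$. Hence
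$$|I|\ge\frac{B\,Q^w}{2^\ell Q^{3\varepsilon\ell}}\ge B\,Q^{(1-5\varepsilon)\ell}\ge BKk^{-5\varepsilon}\ge\tfrac12k^{1-5\varepsilon}.$$

### 3.6 Maximum independent sets are hard to hit

Put $h_0=\min(h(H_a),h(H_{a+1}))$ and $M=Nh_0$. Then
$$M\ge k^{\kappa(1-8\varepsilon)+(1-\kappa)\beta-o(1)}\ge k^{\beta'-8\varepsilon-o(1)},\qquad B\ge\tfrac12k^{1-\kappa}\ge\tfrac12k^{\beta'}.\tag{6}$$

Call a pair of stacks *selected* if it belongs to one of the random matchings. By (L1) and (L2), any given pair is eligible for at most one of these matchings.

Suppose that $R$ meets every independent set of size $k$, and let $y$ be a codeword. By (2) and Lemma 5, in some $y$-group at least $h_0$ labels have both their copies in $R$. Summing over codewords, $R$ contains at least $M$ distinct selected pairs.

A uniformly random perfect matching between two sets of size $B$ contains $j\le B$ prescribed pairs with probability at most $(B-j)!/B!\le(e/B)^j$. By independence, $M$ prescribed pairs are all selected with probability at most $(e/B)^M$.

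Let $n=|V(G)|$, so that $n\le k\,\chi(G)\le k^2$. Put
$$\rho=\Big\lfloor\min\big(M/\ln n,\ \sqrt{MB}/5\big)\Big\rfloor .$$
The probability that some set of at most $\rho$ vertices contains $M$ selected pairs is at most
$$n^\rho\binom{\rho^2}{M}\Big(\frac eB\Big)^M\le e^M\Big(\frac{e^2\rho^2}{MB}\Big)^M\le\Big(\frac{e^3}{25}\Big)^M<1 .$$
So the matchings can be chosen with $h(G)>\rho$. By (6), $h(G)\ge k^{\beta'-8\varepsilon-o(1)}$. This proves (1), and with it Proposition 8. ∎

## 4. Proof of Theorem 1

Let $H=H_k$ be given by Corollary 9. Put $\chi=\chi(H)$ and $h=\min(h(H),k)$. Let $V_1,\dots,V_\chi$ be the colour classes of $H$, each of which has size at most $k$. Let $C$ be a large absolute constant, and choose a prime $q$ with
$$q_0\le q\le2q_0,\qquad q_0=C\delta^{-3}\chi^2k/h=\delta^{-3}k^{o(1)}.$$
We use the points and lines of Lemma 7.

**Step 1: colouring the incidences.** Give each incident point–line pair an independent uniform colour in $[\chi]$. For a set $\Pi$ of points, call a line $L$ *$\Pi$-rich* if, for each colour $j$, at least $\delta q/(8\chi)$ points $v\in\Pi\cap L$ have $(v,L)$ coloured $j$. We claim that some colouring satisfies both of the following.

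1. Every colour occurs on every line.
2. Every $\Pi$ with $|\Pi|\ge\delta q^3/2$ has at least $\delta q^3/8$ rich lines.

The first property fails with probability at most $q^3\chi e^{-q/\chi}<1/2$, since $q\ge C\chi^2$.

For the second, fix $\Pi$. By averaging, at least $\delta q^3/4$ lines contain at least $\delta q/4$ points of $\Pi$. By the Chernoff bound, each such line independently fails to be rich with probability at most
$$\chi e^{-\delta q/(32\chi)}\le2^{-24/\delta}.$$
So the probability that at least $\delta q^3/8$ of these lines fail is at most $2^{q^3}2^{-3q^3}$. Summing over all $\Pi$, the second property fails with probability at most $2^{-q^3}<1/2$.

Fix a colouring with both properties.

**Step 2: the graph.** The vertex set of $G$ is $\mathbb F_q^3\times[k]$, with parts $\{v\}\times[k]$. For each incident pair $(v,L)$, of colour $j$ say, independently choose a uniformly random injection $V_j\to\{v\}\times[k]$. For each line $L$ these injections label $L\times[k]$, and we put the resulting model of $H$ on that set. This is consistent, because the parts are independent sets and two points lie on at most one line. Finally, join the parts over any two noncollinear points completely.

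By Lemma 7, every independent set of $G$ lies in some $L\times[k]$. So Lemma 5 gives $\alpha(G)=k$ and $\mu(G)\ge\mu(H)\ge k^{1-o(1)}$. The number of vertices is $q^3k\le\delta^{-9}k^{1+o(1)}$.

**Step 3: dense subsets.** Fix $U\subseteq V(G)$ with $|U|\ge\delta q^3k$. Let $\Pi$ be the set of points whose parts contain at least $\delta k/2$ vertices of $U$. Then $|\Pi|\ge\delta q^3/2$.

Let $L$ be a $\Pi$-rich line, and let $Z\subseteq V(H)$ have size $h$. If $v\in\Pi\cap L$ and $(v,L)$ has colour $j$, then the image of $Z\cap V_j$ misses $U$ with probability at most $(1-\delta/2)^{|Z\cap V_j|}$. Multiplying over these points, all labels of $Z$ are absent from $U\cap(L\times[k])$ with probability at most $\exp(-\delta^2qh/(16\chi))$.

There are at most $2^{\chi k}$ choices of $Z$. By Lemma 5, the probability that $U\cap(L\times[k])$ contains no independent set of size $k$ is therefore at most
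$$2^{\chi k}\exp\Big(-\frac{C\chi k}{16\delta}\Big)\le2^{-16k/\delta}.$$
These events are independent for different lines. So the probability that $U$ contains no independent set of size $k$ is at most $2^{-2kq^3}$. There are at most $2^{kq^3}$ sets $U$, so some choice of the injections works for all of them.

The complement of $G$ satisfies Theorem 1. ∎

## 5. Proof of Theorem 4

This section uses only Lemma 7. Write
$$\varphi(G,p)=\Pr\big[\alpha(G[W_p])<\alpha(G)\big],$$
which is nonincreasing in $p$. We combine many copies of $G$ so that one copy must be given up in any case, while the choice of that copy remains free. A single damaged copy then costs nothing.

**Lemma 10.** Let $s\ge4$ be an integer, let $p'\in(0,1]$, and put $p=(1-1/s)p'$. Suppose that $8s^7\varphi(G,p)<1$. Then there is a graph $G'$ with more vertices than $G$ such that
$$\frac{\alpha(G')}{|V(G')|}\ge\Big(1-\frac1s\Big)\frac{\alpha(G)}{|V(G)|},\qquad\varphi(G',p')\le\big(8s^7\varphi(G,p)\big)^2 .$$

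*Proof.* Put $a=\alpha(G)$ and $\varphi=\varphi(G,p)$. Choose a prime $q\in[s^2,2s^2]$. In the geometry of Lemma 7, keep only the $sq^2$ points with first coordinate in $\{1,\dots,s\}$. Each of the $q^3$ lines now has $s$ points, numbered by their first coordinates.

Take a copy of $G$, called a *block*, for each point and for each line. There are at most $(1+1/s)q^3\le10s^6$ blocks. Give the vertices of the line blocks independent uniform colours in $[s]$. Form $G'$ by adding the following edges.

- Join the blocks of any two noncollinear points completely.
- For each line $L$ and each $j\in[s]$, join the block of the $j$th point of $L$ completely to the vertices of colour $j$ in the block of $L$.

By Lemma 7, the points whose blocks meet an independent set lie on one line. So there are at most $s$ of them. If there are exactly $s$, then the independent set misses the block of that line. In both cases it meets at most $q^3+s-1$ blocks. Hence, for every colouring,
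$$\alpha(G')\le(q^3+s-1)a.\tag{7}$$

Now retain each vertex independently with probability $p'$. Call a point block *bad* if its retained vertices contain no independent set of size $a$. Call a line block *bad* if, for some $j$, its retained vertices of colours other than $j$ contain no independent set of size $a$.

For a fixed line block and a fixed $j$, those vertices are distributed as $W_p$. So, over the choice of both the colours and the retained vertices, the blocks are bad independently, each with probability at most $s\varphi$.

Suppose that at most one block is bad. Choose a line $L$ that equals the bad line, or avoids the bad point, or is arbitrary if no block is bad. Take a retained independent set of size $a$ from the block of each point of $L$. Each other line $L'$ shares at most one point with $L$, so these choices forbid at most one colour in the block of $L'$. That block therefore also supplies a retained independent set of size $a$. Together these sets attain the bound (7).

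The probability that at least two blocks are bad is at most $\frac12(10s^7\varphi)^2\le(8s^7\varphi)^2<1$. Fix a colouring for which this bound holds. Then equality holds in (7), and both assertions follow. ∎

To prove Theorem 4, put
$$s_j=(j+2)^2,\qquad p_0=p/2,\qquad p_{j+1}=\frac{p_j}{1-1/s_j}.$$
Since $\prod_{j\ge0}(1-1/s_j)=1/2$, every $p_j$ is less than $p$. Let $G_0$ be the complete graph on $\lceil73/p\rceil$ vertices. Then $\varphi(G_0,p_0)\le e^{-36.5}<2^{-52}$.

Define $\psi_0=2^{-52}$ and $\psi_{j+1}=(8s_j^7\psi_j)^2$. By concavity, $\sum_{j\ge0}2^{-j}\log_2(j+2)\le2\log_23$. Therefore
$$2^{-J}\log_2\psi_J=-52+\sum_{j<J}2^{-j}\big(3+14\log_2(j+2)\big)\le-46+28\log_23<-1 .$$
In particular every $\psi_J$ is less than 1, so Lemma 10 applies at each step. It yields graphs $G_J$ of increasing order with
$$\varphi(G_J,p)\le\varphi(G_J,p_J)\le\psi_J\le2^{-2^J},\qquad\frac{\alpha(G_J)}{|V(G_J)|}\ge\frac1{2\lceil73/p\rceil}\ge\frac p{150}.$$
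This proves the first assertion.

For regular examples, let $H$ be the disjoint union of $\lceil300/p\rceil$ copies of $G_J$. Then $\alpha(H)\ge2|V(G_J)|\ge2\Delta(H)$, and $\varphi(H,p)\to0$ as $J\to\infty$. Take two copies of $H$. Join $u$ in the first copy to $v$ in the second whenever $uv\notin E(H)$, including when $u=v$.

The resulting graph is regular of degree $|V(H)|$. An independent set meeting both copies has at most $2\Delta(H)$ vertices, so the independence number is still $\alpha(H)$. Thus the independence ratio is at least $p/300$, and the failure probability is at most $\varphi(H,p)$. ∎

## 6. What remains open

The $o(1)$ in Theorem 1 decays very slowly, and we do not decide whether $F(2,k)=O(k)$.

Bollobás, Erdős and Tuza conjectured that $h(G)=o(n)$ whenever $\alpha(G)\ge cn$ (see [1, 6]). This remains open. The complements of the graphs in Theorem 1 show that its hypothesis cannot be weakened to $\alpha(G)\ge n^{1-o(1)}$.

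The conjecture of [2, 12] holds for $\alpha>1/4$ and fails for $\alpha\le1/300$, and we do not know the threshold. Theorem 4 does not decide Levine's conjecture itself.
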